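\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\W}{\mathbb W}
\newcommand{\A}{\mathcal A}\newcommand{\F}{\mathcal F}\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}\newcommand{\U}{\mathcal U}\newcommand{\Y}{\mathcal Y}
\newcommand{\cS}{\mathcal S}\newcommand{\cW}{\mathcal W}\newcommand{\E}{\mathsf E}
\newcommand{\g}{\mathfrak g}\newcommand{\gh}{\widehat{\mathfrak g}}
\newcommand{\gl}{\mathfrak{gl}}\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\ve}{\varepsilon}\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\eu}{eu}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\Res}{Res}

\title[AGT on ALE spaces in arbitrary rank]{AGT relations for non-abelian quiver gauge theories on ALE spaces}
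\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the AGT correspondence for $U(r)$ gauge theories on the ALE space of type $A_{k-1}$, for all $r$ and $k$. The localized equivariant cohomology of the moduli spaces of framed sheaves is an irreducible module over the coset algebra $\A(r,k)$. The fundamental classes form Whittaker vectors. The Ext operator between any two first Chern classes is a chiral vertex operator of the coset times an explicit Heisenberg factor. The case $r=1$ is due to Pedrini, Sala and Szabo. We also show that the module, the Whittaker vectors and the Ext operators of minuscule weight are the same in all stability chambers of positive level, including the orbifold chamber, where the action extends Nakajima's action of $\widehat{\fsl}_k$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and summary}

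\subsection{AGT relations on ALE spaces in higher rank}

The AGT correspondence \cite{AGT} identifies instanton partition functions on $\mathbb R^4$ with conformal blocks of W-algebras. For $U(r)$ instantons on the minimal resolution $X_k$ of $\C^2/\Z_k$, or on the orbifold itself, the W-algebra should be replaced by a coset \cite{BF,NT,BMT,BBFLT}. It has two forms, related by level-rank duality:
\[
\A(r,k)=\frac{\widehat{\gl}(N)_r}{\widehat{\gl}(N-k)_r}
=\widehat{\gl}(k)_r\times\frac{\widehat{\fsl}(r)_k\times\widehat{\fsl}(r)_{N-k}}{\widehat{\fsl}(r)_N}.
\]
The moduli spaces are quiver varieties of type $\widehat A_{k-1}$, and the two geometries correspond to two stability chambers. As formulated in \cite[Section 1.1]{PSS}, the conjecture has three parts.
\begin{enumerate}
\item Their equivariant cohomology is a Verma module over $\A(r,k)$.
\item The fundamental classes give a Whittaker vector.
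\item The Ext operator is related to an intertwiner of $\A(r,k)$.
\end{enumerate}

For $k=1$, parts (1) and (2) are theorems of Schiffmann--Vasserot \cite{SV} and Maulik--Okounkov \cite{MO}. For (3) see \cite{CO} in rank one, \cite{Ne1} in rank two, and \cite{Ne2,FOS} for the $q$-deformation in any rank. For $r=1$ and the chamber of $X_k$, all three parts are proved in \cite{PSS}. For $r,k\ge2$ there are the results of \cite{BBFLT} on the case $r=k=2$, and the checks of \cite{Wy}. Butson \cite{Bu} states a general version of (1) for toric divisors and outlines an approach to it. Muthiah and Nakajima have announced in lectures a relation between coset modules and the intersection cohomology of instanton moduli spaces. We know of no earlier proof of (1)--(3) for general $r$ and $k$.

\subsection{Summary of results}

We scale the equivariant parameters so that $\ve_1+\ve_2=1$, and put $K=-k\ve_1$. Let $V^K$ be the universal affine vertex algebra of $\gl_r$ at shifted level $K$, and let $\F$ be the vertex algebra of $r$ complex fermions. We use the second form of the coset,
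\[
\A(r,k):=\operatorname{Com}\big(V^{K+k},\,V^K\otimes\F^{\otimes k}\big).
\]
It contains $\widehat{\gl}_k$ at level $r$, and it contains $\cW(\gl_r)^{\otimes k}$. By its Verma modules we mean the multiplicity spaces in the decomposition
\begin{equation}\label{eq:dec}
M_\nu\otimes\F^{\otimes k}=\bigoplus_{j\in\Z^r}M_{\nu+j}\otimes\cS(\nu,j),
\end{equation}
where $M_\nu$ is a generic Verma module of $\widehat{\gl}_r$.

Fix Coulomb parameters $a_1,\dots,a_r$ and holonomies $j_1,\dots,j_r\in\Z_k$. Lift the latter to integers and order them so that $j_1\ge\dots\ge j_r\ge j_1-k$; we call such $j$ \emph{dominant}. Put $\nu_\alpha=-a_\alpha-j_\alpha\ve_1$. Let $\W$ be the total localized equivariant cohomology of the moduli spaces of sheaves on $X_k$ with this framing. It is graded by the instanton number $v_0$ and by the first Chern class, which we encode by a vector $\vec N\in\Z^k$.

\begin{theorem}\label{thm:A}
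There is an isomorphism $\W\cong\cS(\nu,j)$, and this $\A(r,k)$-module is irreducible. The operator $L_0$ acts by $v_0$ plus a constant, and the $k$ fermion charges act by $\vec N$. The subalgebra $\cW(\gl_r)^{\otimes k}$ acts as in \cite{SV,MO} at the $k$ torus-fixed points of $X_k$.
\end{theorem}

Let $G_{\vec N}$ be the sum of the fundamental classes with first Chern class $\vec N$.

\begin{theorem}\label{thm:B}
The vector $G_{\vec N}$ is the component in $\cS(\nu,j)$ of the tensor product of the Whittaker vector of $M_\nu$ with the fermionic highest weight vector of charge $\vec N$. If $A\in\A(r,k)$ has conformal weight $d$ and preserves $\vec N$, then
\[
A_nG_{\vec N}=0\quad\text{for } nr>d,\qquad A_nG_{\vec N}\in\C\,G_{\vec N}\quad\text{for } nr=d .
\]
Pairing with $G_{\vec N}$ is equivariant integration over the components with first Chern class $\vec N$.
\end{theorem}

Now take two framings of rank $r$. Let $\E_{\vec s}$ be the part of the Ext operator from $\W$ to $\W'$ that changes $\vec N$ by $\vec s$. In Section \ref{sec:vo} we attach to $\vec s$ a chiral vertex operator $\Psi_{\vec s}$ of $\A(r,k)$, using representation theory only. Let $J$ and $I$ be the $\gl_r$-currents of $V^K$ and $\F^{\otimes k}$, and put
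\begin{equation}\label{eq:Gamma}
\mathfrak p=\frac{k\tr J-K\tr I}{K(K+k)}\in\A(r,k),\qquad \Gamma=\exp\sum_{n>0}\frac{\mathfrak p_n}{n}.
\end{equation}

\begin{theorem}\label{thm:C}
For every $\vec s$ we have $\E_{\vec s}=c\,\Psi_{\vec s}\,\Gamma^{-1}$, where the nonzero scalar $c$ depends only on $\vec s$ and the two framings.
\end{theorem}

For $r=1$ the operator $\Psi_{\vec s}$ is a lattice vertex operator, and these three theorems reduce to the results of \cite{PSS}. Call $\vec s$ \emph{minuscule} if $|s_i-s_{i'}|\le1$ for all $i,i'$. This includes the case of equal first Chern classes.

\begin{theorem}\label{thm:D}
Let $k\ge2$, and let $\theta$ be any generic stability condition of positive level. The cohomology $\W^\theta$ of the corresponding quiver varieties is isomorphic to $\W$, compatibly with dimension vectors, fundamental classes, integration, and all $\E_{\vec s}$ with $\vec s$ minuscule. In the orbifold chamber, the Chevalley generators of $\widehat{\fsl}_k\subset\A(r,k)$ act as Nakajima's operators, up to a sign on each weight space.
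\end{theorem}

Thus (1)--(3) hold on $X_k$ without restriction. In the other chambers of positive level, (1) and (2) hold, and (3) holds for minuscule $\vec s$. We do not identify the non-minuscule blocks in those chambers. The chambers of negative level are obtained by dualizing the quiver data, and we do not discuss them.

We use several earlier ideas. Splitting the coset into $k$ steps, one for each fixed point of $X_k$, was proposed in \cite{BBFLT,Wy}, and each step is a W-algebra by Arakawa, Creutzig and Linshaw \cite{ACL}. What remains is to show that the three-point functions of one step are the geometric edge factors. This is Theorem \ref{thm:3pt}. For $\fsl_2$ such three-point functions were computed by Bershtein, Feigin and Trufanov \cite{BFT}, using degenerate fields. We use instead embeddings of Verma modules, as in the dynamical Weyl group of Etingof and Varchenko \cite{EV}. For $k=2$, Ohkawa \cite{Oh} compared the two chambers for partition functions with fundamental matter, by Mochizuki's method.

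\subsection{Outline}

Sections \ref{sec:geo} and \ref{sec:alg} set up the geometry and the algebra. Section \ref{sec:R4} treats the Ext operator on $\mathbb R^4$, and Section \ref{sec:3pt} computes the three-point functions. Theorems \ref{thm:A}--\ref{thm:C} are proved in Section \ref{sec:Xk}, and Theorem \ref{thm:D} in Section \ref{sec:wall}. Appendix \ref{app} contains a degree bound.

\section{Moduli spaces and Ext operators}\label{sec:geo}

Parameters are very general complex numbers unless we specialize them. We write $|x|$ for the sum of the entries of a vector, and a bar for the dual of a character. We put $\eu(\sum\pm e^x)=\prod x^{\pm1}$. For $d\ge0$ we put $(x)_d=x(x+1)\cdots(x+d-1)$ and $(x)_{-d}=1/(x-d)_d$.

\subsection{Quiver varieties}

Let $t_1=e^{\ve_1}$ and $t_2=e^{\ve_2}$ be the weights of the coordinates on $\C^2$. Give them the colours $-1$ and $1$ in $\Z_k$, and give $e^{a_\alpha}$ the colour $j_\alpha$. A subscript $i$ on a character denotes its part of colour $i$. Let $\M_\theta(v,w)$ be the quiver variety \cite{Na1} of the cyclic quiver, with framing $W=\sum e^{a_\alpha}$ and tautological bundle $V$. Put
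\[
\U=W-(1-t_1)(1-t_2)V,\qquad h_i=\operatorname{rk}\U_i .
\]
For two framings, the Ext bundle on the product of the quiver varieties has class
\begin{equation}\label{eq:N}
\N=\left[\frac{\overline W\,W'-\overline\U\,\U'}{(1-t_1)(1-t_2)}\right]_0 .
\end{equation}
The bifundamental mass is absorbed in $a'$. On the diagonal, $\N$ is the tangent bundle. The torus-fixed points $P$ are isolated, and their classes $[P]$ form a basis of $\W^\theta=\bigoplus_vH_T^*(\M_\theta(v,w))_{\rm loc}$. The Ext operator, the fundamental class and the integral are
\[
\E[P]=\sum_{P'}\E_{P'P}[P'],\quad \E_{P'P}=\frac{\eu\N(P',P)}{\eu\N(P',P')},\qquad \one=\sum_P\frac{[P]}{\eu\N(P,P)},\qquad \int[P]=1 .
\]

\subsection{The orbifold chamber}

For the positive stability condition we write $\W^+$, or $\mathbb H_a$ if $k=1$. The fixed points are $r$-tuples of partitions $\lambda$. We identify the box $(b,c)$ of $\lambda^\alpha$ with its weight $a_\alpha+(b-1)\ve_1+(c-1)\ve_2$. Let $A_i$ and $R_i$ be the sets of addable and removable boxes of colour $i$. Then $\U_i=\sum_{A_i}e^x-\sum_{R_i}e^{y+1}$. Put
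\[
Y_\lambda(u)=Y_{\lambda,i}(u)=\frac{\prod_{x\in A_i}(u-x)}{\prod_{y\in R_i}(u-y-1)} .
\]
Adding a box $x$ of colour $i$ divides $Y_\lambda$ by $(u-x)(u-x-1)$. If $k=1$, it also multiplies $Y_\lambda$ by $(u-x-\ve_1)(u-x-\ve_2)$. Up to normalization, Nakajima's Hecke operators are
\[
\mathsf e_i[\lambda]=\sum_{y\in R_i}\Res_{u=y+1}Y_\lambda\cdot[\lambda-y],\qquad
\mathsf f_i[\lambda]=\sum_{x\in A_i}\Res_{u=x}Y_\lambda^{-1}\cdot[\lambda+x].
\]

\begin{lemma}\label{lem:rec}
Let $x$ and $y$ be addable boxes of colour $i$ of $\mu$ and $\lambda$ respectively, and let $h=h_i(\mu)$. Then
\[
\E_{\mu+x,\lambda}\Res_{u=x+1}Y_{\mu+x}=(-1)^{h+1}\E_{\mu\lambda}\Res_{u=x}\frac{Y_\lambda}{Y_\mu},\qquad
\E_{\mu,\lambda+y}=(-1)^hY_\mu(y+1)\,\E_{\mu\lambda}.
\]
\end{lemma}

\begin{proof}
Adding $x$ to $\mu$ changes $\N$ by $e^x\overline{\U}_i$, so it multiplies $\eu\N$ by $Y_\lambda(x)$. Adding $y$ to $\lambda$ changes $\N$ by $e^{-y-1}\U'_i$, so it multiplies $\eu\N$ by $(-1)^hY_\mu(y+1)$. Apply both rules with $\lambda=\mu$, $y=x$, and let $a'\to a$. This gives
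\[
\frac{\eu\N(\mu+x,\mu+x)}{\eu\N(\mu,\mu)}=(-1)^{h+1}\,\frac{dY_\mu}{du}(x)\,\Res_{u=x+1}Y_{\mu+x},
\]
and the lemma follows.
\end{proof}

\subsection{The chamber of $X_k$}

Let $\theta$ be positive on the finite simple roots, and of positive level that is sufficiently small for the given $v$. Then $\M_\theta(v,w)$ is the moduli space of framed torsion-free sheaves on the orbifold compactification of $X_k$ \cite{Na3}; see \cite{BPSS} for the fixed points and the Ext bundles. The fixed points $p_1,\dots,p_k$ of $X_k$ have coordinate weights
\[
\ve_1^{(i)}=-(K+i-1),\qquad\ve_2^{(i)}=K+i .
\]

A fixed sheaf has the form $\bigoplus_\alpha\mathcal I_{Z_\alpha}\otimes L_\alpha$. Choose any integer lifts $j_\alpha$, and put $\nu_\alpha=-a_\alpha-j_\alpha\ve_1$. The line bundles are labelled by $\vec n=(n^1,\dots,n^k)$, with $n^i\in\Z^r$ and $\sum_in^i=j$. The weight of $L_\alpha$ at $p_i$ is the $\alpha$-th entry of
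\begin{equation}\label{eq:ai}
a^{(i)}=(K+i-1)\,n^i-\nu^{(i-1)},\qquad \nu^{(i)}=\nu+n^1+\dots+n^i .
\end{equation}
To check this, let $0\le j_\alpha\le k$ and $n_\alpha=(1,\dots,1,0,\dots,0)$. Then \eqref{eq:ai} gives $a_\alpha-(k-j_\alpha)\ve_1$ for $i\le j_\alpha$ and $a_\alpha-j_\alpha\ve_2$ for $i>j_\alpha$. These are the weights of the dual tautological bundle. Adding the $i$-th simple root to $n_\alpha$ twists $L_\alpha$ by the $i$-th exceptional curve. Adding $(1,\dots,1)$ only changes the lift $j_\alpha$.

Put $N_i=|n^i|$. Then $h_i=N_i-N_{i+1}$ for $0<i<k$, and $v_0$ equals $\frac12\sum(n^i_\alpha)^2+\sum\operatorname{length}Z_\alpha$ up to a constant. By the McKay correspondence, the second term of \eqref{eq:N} is the Euler pairing of the two sheaves on $X_k$. Localization therefore gives
\begin{equation}\label{eq:fact}
\W=\bigoplus_{\vec n}\ \bigotimes_{i=1}^k\mathbb H^{(i)}_{a^{(i)}},\qquad
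\E=\sum_{\vec n,\vec n'}\frac{\eu\N(\vec n',\vec n)}{\eu\N(\vec n',\vec n')}\ \bigotimes_{i=1}^k\E^{(i)} .
\end{equation}
Here $\mathbb H^{(i)}$ and $\E^{(i)}$ refer to $\C^2$ with weights $\ve_1^{(i)},\ve_2^{(i)}$, and
\[
\N(\vec n',\vec n)=\left[\frac{\overline W\,W'}{(1-t_1)(1-t_2)}\right]_0-\sum_{i,\alpha,\beta}\frac{e^{a'^{(i)}_\alpha-a^{(i)}_\beta}}{(1-e^{\ve_1^{(i)}})(1-e^{\ve_2^{(i)}})} .
\]

\subsection{Edge factors}

Extend $\nu\in\C^r$ and $n\in\Z^r$ to sequences indexed by $\Z$, by $\nu_{p+r}=\nu_p-K$ and $n_{p+r}=n_p-1$. Define the polynomial
\begin{equation}\label{eq:ell}
\ell_K(\nu,\nu';n,n')=\prod_{\substack{p\ge q\\ n_p>n'_q}}(\nu_p-\nu'_q)_{n_p-n'_q}\ \prod_{\substack{p<q\\ n_p<n'_q}}\frac1{(\nu_p-\nu'_q)_{n_p-n'_q}},
\end{equation}
where $(p,q)$ runs over $\Z^2/\Z(r,r)$. Both products are finite.

\begin{lemma}\label{lem:edge}
We have
\[
\prod_{i=1}^k\ell_{K+i-1}\big(\nu^{(i-1)},\nu'^{(i-1)};n^i,n'^i\big)=\Delta(\nu,\nu';j,j')\,\eu\N(\vec n',\vec n),
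\]
where $\Delta\ne0$ does not depend on $\vec n,\vec n'$. If $j=j'$ is dominant, then $\Delta=1$.
\end{lemma}

\begin{proof}
Let $\mathsf L$ be the character whose weights are the linear factors of \eqref{eq:ell}. Put $a=Kn-\nu$ and $a'=Kn'-\nu'$. Let $[\beta<\alpha]$ be $1$ if $\beta<\alpha$ and $0$ otherwise, and put
\[
\Pi_K(\nu,\nu')=\sum_{\alpha,\beta}\frac{e^{\nu_\beta-\nu'_\alpha-K[\beta<\alpha]}}{(1-t_1t_2)(1-e^{-K})}.
\]
We claim that
\[
\mathsf L=\Pi_K(\nu,\nu')-\Pi_{K+1}(\nu+n,\nu'+n')-\sum_{\alpha,\beta}\frac{e^{a'_\alpha-a_\beta}}{(1-e^{-K})(1-e^{K+1})}.
\]
On the left, collect the terms with $p\equiv\beta$ and $q\equiv\alpha$. The $(\alpha,\beta)$-part of each side depends only on $y=a'_\alpha-a_\beta$ and $d=n_\beta-n'_\alpha-[\beta<\alpha]$. It vanishes for $d=0$. From $d-1$ to $d$ it increases by $(e^{y+Kd}-e^{y+Kd+d})/(1-t_1t_2)$. This proves the claim.

Summing over $i$, the terms $\Pi$ telescope. We obtain $\N(\vec n',\vec n)+\mathsf D$, where
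\[
\mathsf D=\Pi_K(\nu,\nu')-\Pi_{K+k}(\nu+j,\nu'+j')-\left[\frac{\overline W\,W'}{(1-t_1)(1-t_2)}\right]_0 .
\]
Put $\Delta=\eu\mathsf D$. Now let $a,a'$ be the framing weights, and put $d=j_\beta-j'_\alpha-k[\beta<\alpha]$. The first two terms of $\mathsf D$ contribute
\[
\frac{e^{a'_\alpha-a_\beta}}{1-t_1t_2}\Big(\frac{t_1^{-d}}{1-t_1^k}+\frac{t_2^{k+d}}{1-t_2^k}\Big).
\]
This cancels the $(\alpha,\beta)$-part of the third term when $-k\le d\le0$, which holds if $j=j'$ is dominant.
\end{proof}

\section{The coset algebra and its vertex operators}\label{sec:alg}

\subsection{Affine algebra and fermions}

Let $\g=\gl_r$. At shifted level $K$, the algebra $\gh$ is defined by the form $(K-r)\tr XY+\tr X\tr Y$. Its Chevalley generators are $e_p,f_p$ for $p\in\Z_r$, with $f_p=E_{p+1,p}$ and $f_0=E_{1r}t^{-1}$. They define the principal grading. Let $M_\nu$ be the Verma module with highest vector $v_\nu$ of weight $(\nu_\alpha+\alpha-1)_\alpha$. The shifted action of the simple reflection $s_p$ exchanges $\nu_p$ and $\nu_{p+1}$.

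Contravariant forms are taken for the anti-involution $(E_{\alpha\beta}t^n)^*=(-1)^{\alpha-\beta+nr}E_{\beta\alpha}t^{-n}$, so that $f_p^*=-e_p$. The \emph{Whittaker functional} $\omega$ on $M_\nu$ is defined by $\omega(v_\nu)=1$ and $\omega\circ f_p=\omega$, and by $\omega\circ X=0$ for all lowering generators $X$ of higher principal degree. The Whittaker vector $\mathsf w$ is the vector of the completed module that represents $\omega$.

We realize $\F$ as the semi-infinite wedge space of $\C^r[t^{\pm1}]$, with basis $\mathbf e_p$ ($p\in\Z$) and $t\mathbf e_p=\mathbf e_{p-r}$. Let $\psi_p=\mathbf e_p\wedge$, and let $\psi_p^*$ be the contraction. The part of charge $N$ is an irreducible level one module with highest vector $\Lambda_N=\mathbf e_N\wedge\mathbf e_{N-1}\wedge\cdots$, of norm $1$. The weight of $\Lambda_N$ is $n_p=\lfloor(N-p)/r\rfloor+1$. The extremal vector $|n\rangle$ of weight $n\in\Z^r$ has energy $\frac12\sum n_\alpha^2$. We put $\Lambda_{\vec N}=\bigotimes_i\Lambda_{N_i}$ and $\omega_{\vec N}=\omega\otimes\langle\Lambda_{\vec N},\cdot\rangle$.

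For very general $(\nu,K)$, the decomposition \eqref{eq:dec} follows from the Kac--Kazhdan theorem \cite{KK}. The space $\cS(\nu,j)$ consists of the singular vectors of weight $\nu+j$. Taking the coefficient of $v_\nu$, which we call the \emph{leading term}, identifies it with the weight space $\F^{\otimes k}[j]$.

Singular vectors are expressed through their leading terms by the inverse Shapovalov form. In nonzero degree this inverse tends to $0$ when $(\nu,K)$ tends to infinity along a general ray. Hence:
\begin{equation}\label{eq:limit}
\parbox{0.85\textwidth}{In this limit, the matrix elements of a fermionic operator between singular vectors tend to its matrix elements between their leading terms.}
\end{equation}

\subsection{One coset step}

Put $\sigma=-K(K+1)$. Let $F_a$ be the Fock space of $r$ bosons
\[
b^\alpha(z)=a_\alpha+\sum_{n\ne0}b^\alpha_nz^{-n},\qquad [b^\alpha_m,b^\beta_n]=-\sigma\,m\,\delta_{\alpha\beta}\,\delta_{m+n,0}.
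\]
Put $B=\sum_\alpha b^\alpha$ and $D=z\partial_z$. The Miura operator is
\begin{equation}\label{eq:miura}
\cW=(D-b^1(z))\cdots(D-b^r(z))=z^r(\partial_z-\mathsf b^1(z))\cdots(\partial_z-\mathsf b^r(z)),
\end{equation}
where $z\mathsf b^\alpha=b^\alpha-r+\alpha$. Write $\cW=z^r\sum_d\partial_z^{r-d}\circ W^{(d)}(z)$. The fields $W^{(d)}$ generate $\cW(\gl_r)$. The highest weight of $F_a$ depends only on $a$ up to permutation, and for very general $a$ the module $F_a$ is an irreducible Verma module.

We use \cite[Main Theorems 2 and 3(2)]{ACL}, with a Heisenberg factor added. For $K\notin\mathbb Q$ there is an isomorphism $\A(r,1)\cong\cW(\gl_r)$, with $B_n=K\tr I_n-\tr J_n$ for $n\ne0$, that has the following property. If $M_\nu$ and $M_{\nu+n}$ are replaced by Weyl modules, then the multiplicity space is the irreducible module with highest weight $a=Kn-\nu$.

The singular vector with leading term $|n\rangle$ depends rationally on $\nu$, and sufficiently dominant weights are Zariski dense. So this vector has highest weight $Kn-\nu$ for very general $\nu$ as well. Comparing characters, we get
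\begin{equation}\label{eq:SF}
\cS(\nu,n)\cong F_{Kn-\nu}\qquad(k=1).
\end{equation}

\subsection{Chiral vertex operators}\label{sec:vo}

Let $\mathfrak q\subset\g$ be the stabilizer of the line through $\mathbf u=(1,\dots,1)\in\C^r$. For $X\in\mathfrak q$ write $X\mathbf u=\chi(X)\mathbf u$. Let $P_m$ be the $\gh$-module at the point $t=1$ induced from the character $X(t)\mapsto m\,\chi(X(1))$ of $\{X\in\g[[t-1]]:X(1)\in\mathfrak q\}$. In a basis of $\C^r$ that starts with $\mathbf u$, it is the parabolic Verma module with highest vector $v_m$ of weight $m\epsilon_1$. Here $\epsilon_1,\dots,\epsilon_r$ is the standard basis of $\Z^r$.

Let $m=|\nu'|-|\nu|$. Place $M_\nu$, $P_m$ and $M_{\nu'}$ at $0$, $1$ and $\infty$. The algebra $\g[t^{\pm1},(t-1)^{-1}]$ and the three inducing subalgebras together span the three loop algebras, and their intersection consists of the scalar matrices. So there is a unique invariant trilinear form $\langle x',\Y(y)x\rangle$ that equals $1$ on the highest vectors. It exists for all $\nu,\nu'$ and is polynomial in them.

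Each generator acting on $v_m$ can be traded for Cartan elements at $0$ and $\infty$. Hence, for $y\in U(\gh)_{\le d}\,v_m$, the polynomial $\langle v_{\nu'},\Y(y)v_\nu\rangle$ has degree at most $d$ at fixed $m$. The operator $\Phi=\Y(v_m)$ is determined up to a scalar by
\begin{equation}\label{eq:prim}
[X(t),\Phi]=m\,\chi(X(1))\,\Phi\qquad\text{for } X\in\g[t^{\pm1}] \text{ with } X(1)\in\mathfrak q .
\end{equation}

We extend $\Y$ to $P_m\otimes\F^{\otimes k}$ by the fermionic vertex operators at $z=1$. To fix signs we use their ordinary tensor product; it differs from the super tensor product by a sign that depends only on the charges. The map $\Y$ satisfies the Ward identities for all fields of the vertex algebra \cite[Section 9.3]{FB}.

For very general $m$ and $s\in\Z$, let $\zeta_s\in P_m\otimes\F$ be the singular vector with leading term $|s\epsilon_1\rangle$, in the basis starting with $\mathbf u$. It generates a copy of $P_{m+s}$ at shifted level $K+1$. For example, $\Y(\zeta_0)=\Phi\otimes1$ and $\Y(\zeta_1)=\Phi\otimes\sum_p\psi_p$. Iterating, we obtain singular vectors $\zeta_{\vec s}\in P_m\otimes\F^{\otimes k}$ for all $\vec s\in\Z^k$.

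The operator $\Y(\zeta_{\vec s})$ satisfies \eqref{eq:prim} for the diagonal action, with $m+|\vec s|$ in place of $m$. By uniqueness it decomposes under \eqref{eq:dec} as
\[
\Y(\zeta_{\vec s})=\sum_{j,j'}\Phi\otimes\Psi_{\vec s},\qquad\langle x',\Psi_{\vec s}\,x\rangle=\langle x',\Y(\zeta_{\vec s})x\rangle\quad\text{for singular }x,x'.
\]
This defines the chiral vertex operator $\Psi_{\vec s}$ from $\cS(\nu,j)$ to the completion of $\cS(\nu',j')$, where $|j'|-|j|=|\vec s|$.

\begin{lemma}\label{lem:local}
For $k=1$ we have $(\cW'\Psi_s-\Psi_s\cW)\circ(1-z)=0$, where $\cW'$ is the Miura operator of the target.
\end{lemma}

\begin{proof}
By the commutator formula, it suffices to show that $zW^{(d)}(z)\zeta_s$ is regular at $z=0$ for all $d$. This condition is rational in $m$. So we may take $m$ to be a large positive integer and replace $P_m$ by the Weyl module, which agrees with it in bounded depth. By \cite{ACL}, $\zeta_s$ then generates the irreducible module with highest weight $(r-1,\dots,1,Ks-m)$.

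This module is a subquotient of the Fock module in which $\mathsf b^1,\dots,\mathsf b^{r-1}$ have vanishing zero modes. Apply $(\partial_z-\mathsf b^1)\cdots(\partial_z-\mathsf b^r)\circ z$ to its vacuum. The factor $z$ cancels the pole of $\mathsf b^r$, and the other bosons act regularly. So all coefficients are regular, as required.
\end{proof}

\section{AGT relations on $\mathbb R^4$}\label{sec:R4}

In this section $k=1$, so that $\sigma=\ve_1\ve_2$ and $\Gamma=\exp\sum_{n>0}B_n/(n\sigma)$. Put
\[
H=-\frac1\sigma\bigg(\sum_\alpha\Big(\frac16\oint{:}b^\alpha(z)^3{:}\,\frac{dz}{2\pi iz}+\frac12\sum_{n>0}n\,b^\alpha_{-n}b^\alpha_n\Big)+\sum_{\alpha<\beta}\sum_{n>0}n\,b^\beta_{-n}b^\alpha_n\bigg).
\]
We use the following result of \cite[Chapters 12, 14, 19]{MO}; see also \cite{SV}. There is a graded isomorphism $\mathbb H_a\cong F_a$, sending $[\emptyset]$ to the vacuum, such that
\begin{equation}\label{eq:MO}
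H[\lambda]=\Big(\text{const}+\sum_{x\in\lambda}\big(x+\tfrac12\big)\Big)[\lambda],\qquad B_1=(-1)^{r+1}\mathsf e_0 .
\end{equation}
That is, $H$ is multiplication by $c_1(V)$ up to a shift, and $B_1$ is the first Baranovsky operator. The geometric action of $\cW(\gl_r)$ is the one given by \eqref{eq:miura}.

The next theorem is a form of the relation found in \cite{AFLT,FL}, and is the cohomological counterpart of results in \cite{Ne2,FOS}. We prove it because we need this exact form. The use of a Gauss decomposition comes from \cite{Ne2}. For $r=1$, $\cW$ is the Lax operator of Nazarov and Sklyanin \cite{NS}; see \cite{Mi} for $q$-deformed Lax operators in higher rank.

\begin{theorem}\label{thm:R4}
Suppose that an operator $\Psi$ from $F_a$ to the completion of $F_{a'}$ satisfies $(\cW'\Psi-\Psi\cW)\circ(1-z)=0$. Then $\Psi=\Psi_{\emptyset\emptyset}\,\E\,\Gamma$.
\end{theorem}

\begin{proof}
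Let $\cW$ act on $F_a\otimes z^u\C[z^{\pm1}]$, where $u$ is an indeterminate. Its matrix entry from $z^{u+q}$ to $z^{u+p}$ is an operator of degree $p-q$. The grading of $F_a$ is bounded below and $\cW=u^r+O(u^{r-1})$. So there is a Gauss decomposition $\cW=LYU$ over $\C(u)$. Here $L$ and $U$ are unitriangular, $L$ raises and $U$ lowers the power of $z$, and $Y$ is diagonal. Write $Y_{pp}=Y(u+p)$ and $U_{p,p+1}=S(u+p)$. For fixed input and output degrees, all sums below are finite.

\emph{Step 1: the operator $S(u)$.} A dot denotes $z\,d/dz$, and the subscripts $\pm$ denote the parts with $\pm n>0$. We claim that
\begin{equation}\label{eq:lax}
\big(H-\tfrac12D^2-\dot B_-\big)\,\cW=\cW\,\big(H-\tfrac12D^2+\dot B_+\big).
\end{equation}
For $r=1$ this follows from $[H,b]={:}b\dot b{:}-\frac12(\ddot b_+-\ddot b_-)$. In general, apply the case $r=1$ to each factor of $\cW$. Then move each $\dot b_-^\alpha$ to the far left and each $\dot b_+^\alpha$ to the far right. This produces the terms in which a factor $D-b^\alpha$ is replaced by $\sum_{\beta>\alpha}\ddot b_-^\beta-\sum_{\beta<\alpha}\ddot b_+^\beta$. They cancel against the commutator with the last sum in $H$.

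Multiply \eqref{eq:lax} by $L^{-1}$ on the left and by $U^{-1}$ on the right. The two sides are triangular in opposite directions, so both are diagonal. Hence $[H,Y(u)]=0$ and $U(H-\frac12D^2+\dot B_+)=(H-\frac12D^2)U$. The $(0,1)$ entry of the last identity and \eqref{eq:MO} give
\begin{equation}\label{eq:S}
S(u)_{\mu,\mu+x}=\frac{(B_1)_{\mu,\mu+x}}{x-u},
\end{equation}
and all other matrix elements of $S(u)$ vanish.

\emph{Step 2: the operator $Y(u)$.} For $n>0$, the operator $B_n+\sigma z^n$ commutes with each factor of $\cW$. For $n=1$, the same multiplication by $L^{-1}$ and $U^{-1}$ gives, in the $(0,0)$ entry,
\[
Y(u)^{-1}B_1Y(u)=B_1+\sigma\big(S(u)-S(u-1)\big).
\]
The diagonal operator $Y^{\rm geo}$ with eigenvalues $Y_\lambda(u)$ satisfies the same identity, because
\[
1+\frac{\sigma}{(u-x)(u-x-1)}=\frac{(u-x-\ve_1)(u-x-\ve_2)}{(u-x)(u-x-1)}.
\]
So $Y^{\rm geo}Y^{-1}$ commutes with $B_1$ and $H$, and hence with all $S(u')$. It fixes the vacuum. By \eqref{eq:S}, the operators $S(u')$ have no common kernel in positive degree. Induction on the degree now gives $Y=Y^{\rm geo}$.

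\emph{Step 3: the recursion.} The operator $\Gamma^{-1}(1-z)=\exp\big(-\sum_{n>0}(B_n+\sigma z^n)/(n\sigma)\big)$ commutes with $\cW$. So $X=\Psi\Gamma^{-1}$ satisfies $(1-z)X\cW=\cW'X(1-z)$. Multiply by $L'^{-1}$ on the left and by $U^{-1}$ on the right, and take the $(0,0)$ entry:
\[
Y'(u)^{-1}XY(u)=X-S'(u)X+XS(u-1).
\]
In the fixed point basis this reads
\[
X_{\mu\lambda}\frac{Y_\lambda(u)}{Y_\mu(u)}=X_{\mu\lambda}+\sum_x\frac{(B_1)_{\mu,\mu+x}X_{\mu+x,\lambda}}{u-x}-\sum_y\frac{X_{\mu,\lambda-y}(B_1)_{\lambda-y,\lambda}}{u-y-1}.
\]
The poles are distinct, and the residues give exactly the two recursions of Lemma \ref{lem:rec}, with $h=r$. These determine $X$ from $X_{\emptyset\emptyset}=\Psi_{\emptyset\emptyset}$.
\end{proof}

\section{Three-point functions of one coset step}\label{sec:3pt}

We keep $k=1$. Let $\xi_n(\nu)$ be the singular vector with leading term proportional to $|n\rangle$, normalized by $\omega_N(\xi_n)=1$, where $N=|n|$. The next lemma shows that this is possible.

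\begin{lemma}\label{lem:refl}
The vector $\xi_n(\nu)$ is well defined and rational in $\nu$. Let $r\ge2$, and let $\nu$ be very general subject to $\nu_p-\nu_{p+1}=d$, where $d$ is a sufficiently large integer. Embed $M_{s_p\nu}$ in $M_\nu$ by $v_{s_p\nu}=f_p^dv_\nu$. Then
\[
f_p^{\,d+n_p-n_{p+1}}\,\xi_n(\nu)=\xi_{s_pn}(s_p\nu).
\]
\end{lemma}

\begin{proof}
If $n$ is the weight of $\Lambda_N$, then $\xi_n=v_\nu\otimes\Lambda_N$. Every other $n$ with $|n|=N$ is reached by simple reflections, so we argue by induction. For large $d$, the rational vectors involved are regular at $\nu$ and $s_p\nu$.

The left side is singular, and $\omega_N$ takes the value $1$ on it. Its image in $(M_\nu/M_{s_p\nu})\otimes\F$ is a highest vector of negative weight in an integrable $\fsl_2$-module, so it is zero. Thus the vector lies in $M_{s_p\nu}\otimes\F$. The module $M_{s_p\nu}$ is irreducible \cite{KK}, so the vector is determined by its leading term. That term has the weight and energy of $|s_pn\rangle$, and is therefore proportional to it. Finally, $\omega$ restricts to the Whittaker functional of $M_{s_p\nu}$.
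\end{proof}

\begin{theorem}\label{thm:3pt}
For each $s\in\Z$ there is a constant $c_s(m,K)\ne0$, with $c_0=c_1=1$, such that
\[
\big\langle\xi_{n'}(\nu'),\Y(\zeta_s)\,\xi_n(\nu)\big\rangle=c_s\,\ell_K(\nu,\nu';n,n')\qquad\text{whenever } |n'|-|n|=s .
\]
In particular $\langle\xi_n,\xi_n\rangle=\ell_K(\nu,\nu;n,n)$.
\end{theorem}

\begin{proof}
Fix $m$ and $K$. Let $C(\nu,\nu';n,n')$ be the left side, and put $\mathcal R=C/\ell_K$. This is a rational function on the hyperplane $|\nu'|-|\nu|=m$.

\emph{Step 1: reflections.} Let $r\ge2$. The loops $f_p-E_{p+1,p+1}$ and $e_p-E_{pp}$ kill $\mathbf u$ at $t=1$. By \eqref{eq:prim} they commute with $\Phi$, so
\begin{equation}\label{eq:poch}
\langle v_{\nu'},\Phi f_p^dv_\nu\rangle=(\nu_{p+1}-\nu'_{p+1})_d,\qquad\langle f_p^dv_{\nu'},\Phi v_\nu\rangle=(\nu_p-\nu'_p)_d .
\end{equation}
The same formulas hold for $\Y(\zeta_s)$ between singular vectors, with $\nu+n$ and $\nu'+n'$ in place of $\nu$ and $\nu'$.

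Take $\nu$ as in Lemma \ref{lem:refl}, and put $x=\nu_{p+1}-\nu'_{p+1}$. By uniqueness and \eqref{eq:poch}, the trilinear form restricts on $M_{s_p\nu}$ to $(x)_d$ times the normalized form. Hence
\[
(x)_d\;C(s_p\nu,\nu';s_pn,n')=(x+n_{p+1}-n'_{p+1})_{d+n_p-n_{p+1}}\;C(\nu,\nu';n,n').
\]
Equivalently,
\[
C(s_p\nu,\nu';s_pn,n')=\frac{(\nu_p-\nu'_{p+1})_{n_p-n'_{p+1}}}{(\nu_{p+1}-\nu'_{p+1})_{n_{p+1}-n'_{p+1}}}\;C(\nu,\nu';n,n').
\]
This holds for all large $d$, so it holds identically. The function \eqref{eq:ell} changes by the same factor, because only the pairs $(p,p+1)$ and $(p+1,p+1)$ move between its two products.

In the same way, the second formula of \eqref{eq:poch} shows that $s_p$ acting on $(\nu',n')$ multiplies both $C$ and $\ell_K$ by
\[
(\nu_p-\nu'_{p+1})_{n_p-n'_{p+1}}\big/(\nu_p-\nu'_p)_{n_p-n'_p}.
\]
So $\mathcal R$ is invariant under the affine Weyl group acting on $(\nu,n)$, and separately on $(\nu',n')$. It remains to study the function $\mathcal R_N$ obtained by taking for $n,n'$ the weights of $\Lambda_N,\Lambda_{N+s}$.

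\emph{Step 2: $\mathcal R_N$ is constant.} For $r=1$, both $C$ and $\ell_K$ depend only on $m$. Let $r\ge2$. For these $n,n'$ the function $C$ is a polynomial. So the poles of $\mathcal R_N$ lie on hyperplanes where a factor of $\ell_K$ vanishes. On such a hyperplane some $a'_\alpha-a_\beta$ is constant, where $a=Kn-\nu$ and $a'=Kn'-\nu'$.

Translations in the affine Weyl group preserve $a$. Use one to arrange $n_\beta-n'_\alpha=[\beta<\alpha]$. Then $\ell_K$ has no factor with $p\equiv\beta$ and $q\equiv\alpha$, and its other factors define different hyperplanes because $m$ is general. The poles of $C$ involve $\nu$ alone or $\nu'$ alone. So $\mathcal R$ is regular along the given hyperplane, and $\mathcal R_N$ is a polynomial.

Now count degrees for the weights of $\Lambda_N,\Lambda_{N+s}$. For fixed $h=p-q$, the integers $n_p-n'_q$ with $q\in\Z_r$ all have the same weak sign, and their sum is $-h-s$. Hence
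\[
\deg\ell_K=\sum_{h\ge0}\max(-h-s,0)+\sum_{h<0}\max(h+s,0)=\tfrac12s(s-1).
\]
By Lemma \ref{lem:deg} and the degree estimate of Section \ref{sec:vo}, $\deg C\le\frac12s(s-1)$. So $\mathcal R_N$ is constant.

\emph{Step 3: independence of $N$.} Let $g\in GL_r(\C[t^{\pm1}])$ be the shift $\mathbf e_p\mapsto\mathbf e_{p+1}$. Conjugation by $g$ permutes the Chevalley generators cyclically. At $0$ and $\infty$ it is implemented by isomorphisms that shift the sequences $\nu,\nu'$ and send $\Lambda_N$ to $\Lambda_{N+1}$.

Since $g(1)$ is a permutation matrix, near $t=1$ the loop $g$ is a product of exponentials of elements $X\in\g[[t-1]]$ with $X(1)\mathbf u=0$. These elements kill $v_m$, the fermionic vacuum and $\zeta_s$. By uniqueness of the trilinear forms, $C$ is invariant under the simultaneous shift of $\nu,\nu',n,n'$. So is $\ell_K$. Hence $\mathcal R_N=c_s$ for all $N$.

\emph{Step 4: nonvanishing.} Suppose that $c_s=0$. Then $\Y(\zeta_s)=0$, by Lemma \ref{lem:local} and Theorem \ref{thm:R4}. The kernel of $\Y$ is a submodule of the irreducible $V^K\otimes\F$-module $P_m\otimes\F$, and $\Y\ne0$. This is a contradiction.

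The values $c_0=c_1=1$ follow from the formulas for $\Y(\zeta_0)$ and $\Y(\zeta_1)$. For the norm, take $s=0$ and $\nu'=\nu$, so that $\Phi$ is the identity.
\end{proof}

\section{AGT relations on $X_k$}\label{sec:Xk}

In this section $j$ and $j'$ need not be dominant.

\subsection{The representation}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Apply \eqref{eq:dec} to one copy of $\F$ at a time. The $i$-th step starts at shifted level $K+i-1$ and weight $\nu^{(i-1)}$. By \eqref{eq:SF}, \eqref{eq:ai}, \eqref{eq:MO} and \eqref{eq:fact},
\begin{equation}\label{eq:iso}
\cS(\nu,j)=\bigoplus_{\vec n}\bigotimes_i\cS(\nu^{(i-1)},n^i)\cong\bigoplus_{\vec n}\bigotimes_iF_{a^{(i)}}\cong\W .
\end{equation}
We normalize this isomorphism by sending the iterated singular vector $\xi_{\vec n}=\bigotimes_i\xi_{n^i}$ to the class of $\bigoplus_\alpha L_\alpha$. The gradings agree by the formula for $v_0$.

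The summands of \eqref{eq:iso} are irreducible and pairwise non-isomorphic over $\cW(\gl_r)^{\otimes k}$. So every submodule is a sum of some of them. In the limit \eqref{eq:limit}, the leading term of $\xi_{\vec n}$ becomes proportional to $\bigotimes_i|n^i\rangle$. Hence a mode of the $\widehat{\fsl}_k$-currents has a nonzero matrix element between $\xi_{\vec n}$ and $\xi_{\vec n'}$ whenever $\vec n'$ arises from $\vec n$ by moving one unit from $n^i_\alpha$ to $n^{i'}_\alpha$. These moves connect all $\vec n$, so the module is irreducible.
\end{proof}

\subsection{The Ext operator}

\begin{proof}[Proof of Theorem \ref{thm:C}]
By uniqueness of the trilinear forms, the block of $\Psi_{\vec s}$ from $\vec n$ to $\vec n'$ is the tensor product of the $k$ one-step operators $\Psi_{s_i}$. By Lemma \ref{lem:local} and Theorems \ref{thm:R4} and \ref{thm:3pt}, the $i$-th factor is
\[
c_{s_i}\,\frac{\ell_{K+i-1}(\nu^{(i-1)},\nu'^{(i-1)};n^i,n'^i)}{\ell_{K+i-1}(\nu'^{(i-1)},\nu'^{(i-1)};n'^i,n'^i)}\ \E^{(i)}\,\Gamma^{(i)} .
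\]
Here $c_{s_i}$ is evaluated at $(m+s_1+\dots+s_{i-1},K+i-1)$.

Let $J^{(i)}$ be the diagonal current after $i$ steps. The Heisenberg field in $\Gamma^{(i)}$ is $\tr J^{(i-1)}/(K+i-1)-\tr J^{(i)}/(K+i)$. These fields add up to $\mathfrak p$, so $\prod_i\Gamma^{(i)}=\Gamma$. Lemma \ref{lem:edge} and \eqref{eq:fact} now give
\begin{equation}\label{eq:main}
\Psi_{\vec s}=\frac{\Delta(\nu,\nu';j,j')}{\Delta(\nu',\nu';j',j')}\Big(\prod_ic_{s_i}\Big)\,\E_{\vec s}\,\Gamma .
\end{equation}
This proves the theorem.
\end{proof}

\subsection{Gaiotto states}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We let the mass tend to infinity in \eqref{eq:main}, with $\vec s=0$. Suppose that all entries of $\nu-\nu'$ are shifted by a large parameter $\mathsf m$. The loop $E_{\alpha\beta}t^n-E_{\alpha\alpha}$ commutes with $\Phi$. So a monomial of length $d$ in lowering generators contributes $\mathsf m^d+O(\mathsf m^{d-1})$, as in \eqref{eq:poch}. Its length equals its principal degree only if it is a product of the $f_p$. Thus, for $x\in M_\nu$ of principal degree $d$,
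\begin{equation}\label{eq:asym}
\langle v_{\nu'},\Phi x\rangle=\mathsf m^d\big(\omega(x)+O(\mathsf m^{-1})\big).
\end{equation}
The same holds with the roles of the two modules exchanged.

Fix $\nu$ and $j$, and let $P$ be a fixed point with first Chern class $\vec N$. The vector $x_0'=v_{\nu'}\otimes\Lambda_{\vec N}$ is one of the $\xi_{\vec n'}$, and has norm $1$. By \eqref{eq:asym}, the coefficient of $\mathsf m^d$ in $\langle x_0',\Psi_0[P]\rangle$ is $\omega_{\vec N}([P])$, where $d$ is the principal degree of $[P]$ above $\Lambda_{\vec N}$.

By \eqref{eq:main}, the same matrix element is a monic polynomial in $\mathsf m$. Its degree grows by $r$ with each added box, so $\Gamma$ contributes only lower order terms. The number $d$ also grows by $r$ with each box. The two degrees agree when $P$ is a sum of line bundles, since $\omega_{\vec N}(\xi_{\vec n})=1$. Therefore $\omega_{\vec N}([P])=1$ for all $P$. In other words, $\omega_{\vec N}$ is integration.

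Next fix $\nu'$ and a dominant $j'$, and consider $\Psi_0(v_\nu\otimes\Lambda_{\vec N})$. By \eqref{eq:asym}, its leading coefficient in each degree is the vector that represents $\omega_{\vec N}$, namely the component of $\mathsf w\otimes\Lambda_{\vec N}$. By \eqref{eq:main} and Lemma \ref{lem:edge}, this coefficient is $\sum[P']/\eu\N(P',P')=G_{\vec N}$.

Finally, let $A$ be as in the theorem. Then $A_n$ lowers the principal degree by $nr$. It is a sum of terms, each a product of at most $d$ currents $J$ and of a fermionic operator that preserves $\vec N$. The fermionic operator kills $\Lambda_{\vec N}$ if it lowers the degree. By the PBW theorem, a product of $b$ currents kills $\mathsf w$ if it lowers the degree by more than $b$, and acts by a scalar if it lowers the degree by exactly $b$. A term with $d$ currents contains no fermions. So $A_n$ kills $\mathsf w\otimes\Lambda_{\vec N}$ for $nr>d$, and acts on it by a scalar for $nr=d$. Since $A_n$ respects \eqref{eq:dec}, the same holds for $G_{\vec N}$.
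\end{proof}

\subsection{Quiver gauge theories}

By localization, the partition function of a linear quiver with gauge groups $U(r)$ and fixed first Chern classes is a vacuum matrix element of a product of operators $z_b^{v_0}\E_{\vec s_b}z_b^{-v_0}$. For a cyclic quiver it is a trace of such a product.

\begin{corollary}
The partition function of the pure $U(r)$ theory on $X_k$ with first Chern class $\vec N$ is $\langle G_{\vec N},q^{v_0}G_{\vec N}\rangle$. Up to normalization, the partition function of a linear quiver is the genus zero conformal block of the fields $\Psi_{\vec s_b}(z_b)$, times
\[
\prod_{b<b'}(1-z_{b'}/z_b)^{\pi_{b'}} .
\]
Here the fields are numbered from left to right, and $\pi_b=(|a'|-|a|)/(k\ve_1\ve_2)$, where $a$ and $a'$ are the framing weights of the source and target of the $b$-th field. For a cyclic quiver, it is the corresponding trace of the fields $\Psi_{\vec s_b}\Gamma^{-1}$.
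\end{corollary}

\begin{proof}
Use Theorems \ref{thm:B} and \ref{thm:C}. In the linear case, move each $\Gamma^{-1}$ to the right. By \eqref{eq:Gamma}, $[\mathfrak p_n,\Psi_{\vec s}]=\pi\Psi_{\vec s}$, where
\[
\pi=\frac{km-K|\vec s|}{K(K+k)}=\frac{|a'|-|a|}{k\ve_1\ve_2}.\qedhere
\]
\end{proof}

\section{Wall-crossing}\label{sec:wall}

Let $k\ge2$. We prove Theorem \ref{thm:D}.

\subsection{Reflections in the orbifold chamber}

Fix a colour $i$, and omit it from the notation. In the commutator $[\mathsf e,\mathsf f]$ the off-diagonal terms cancel. The diagonal entry at $\lambda$ is the sum of the residues of $Y_\lambda(u+1)/Y_\lambda(u)$, which is $h$. So $\mathsf e,\mathsf f,h$ form an $\fsl_2$-triple. Put
\[
\tau=\tau_i=\exp(\mathsf f)\exp(-\mathsf e)\exp(\mathsf f)\,(-1)^{h(h-1)/2}.
\]
This is an involution of $\W^+$. Let $\E^{[d]}$ be the part of $\E$ that changes $h$ by $d$; the two framings may have different ranks. Residue arguments like the next one appear in \cite{BMZ} for $k=1$.

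\begin{lemma}\label{lem:tau}
\begin{enumerate}
\item[(a)] $\E^{[0]}$ commutes with $\mathsf e$ and $\mathsf f$. Moreover $[\mathsf e,\E^{[1]}]=[\mathsf f,\E^{[-1]}]=0$, and
\[
[\mathsf e,\E^{[-1]}]=\E^{[1]}(-1)^h,\qquad[\mathsf f,\E^{[1]}]=\E^{[-1]}(-1)^h .
\]
Hence $\tau\E^{[d]}=\E^{[-d]}\tau$ for $|d|\le1$.
\item[(b)] If $\lambda$ has no removable box of colour $i$, then $\tau[\lambda]=[\lambda\cup A_i]$.
\item[(c)] The map $\tau$ preserves fundamental classes and integration.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Lemma \ref{lem:rec},
\[
[\mathsf e,\E]_{\mu\lambda}=(-1)^{h(\mu)+1}\E_{\mu\lambda}\sum\Res\frac{Y_\lambda(u)}{Y_\mu(u)},\qquad
[\mathsf f,\E]_{\mu\lambda}=(-1)^{h(\mu)+1}\E_{\mu\lambda}\sum\Res\frac{Y_\mu(u+1)}{Y_\lambda(u)},
\]
where the sums run over all finite poles. For a monic rational function such a sum is $1$ in degree $-1$, and $0$ in lower degree. This gives the commutators. So $\E^{[0]}$ is invariant and $\E^{[\pm1]}$ form a doublet. The sign in the definition of $\tau$ absorbs the factors $(-1)^h$.

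(b) Here $[\lambda]$ is a highest vector, so $\tau[\lambda]=(-1)^{h(h-1)/2}\,\mathsf f^h[\lambda]/h!$. Adding the boxes in the order $x_1,\dots,x_h$ contributes $\prod_{b<c}(x_c-x_b-1)/(x_b-x_c)$. The sum over all orders is $(-1)^{h(h-1)/2}\,h!$.

(c) Since $\tau^2=1$, it suffices to treat a component with $h\ge0$. Let the source framing have rank $h$ and colour $i$, and subtract a large $\mathsf m$ from all its weights. By (a) and (b), $\tau\E^{[0]}[\emptyset]=\E^{[0]}[A_i]$. All weights of $\N$ have the form $\mathsf m+\text{const}$. So on each component the leading coefficients of $\E^{[0]}[\emptyset]$ and $\E^{[0]}[A_i]$ are the fundamental classes. For integration, use this auxiliary framing as the target instead.
\end{proof}

\subsection{Comparison of chambers}

The hyperplanes of the real roots cut the half-space of positive level into alcoves. The affine Weyl group permutes them simply transitively. Let $C_+$ be the orbifold chamber. The reflection functors \cite{Na2} are equivariant isomorphisms $\M_\theta(v,w)\cong\M_{s_i\theta}(s_i*v,w)$. They add $\U_i$ or $(t_1t_2)^{-1}\U_i$ to $V_i$, according to the sign of $\theta_i$. Adding $Q$ to $V_i$ and $Q'$ to $V_i'$ changes \eqref{eq:N} by
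\[
\overline\U_i\,Q'+(t_1t_2)^{-1}\overline Q\,\U'_i-\big(1+(t_1t_2)^{-1}\big)\overline Q\,Q' .
\]
This vanishes in both cases. So the reflection functors preserve $\E$, fundamental classes and integration.

Take a minimal gallery of alcoves starting at $C_+$. The reflection functors along it identify $\W^C$ with $\W^+$ for each alcove $C$ of the gallery. For consecutive alcoves $C,C'$, these identifications differ on dimension vectors by a simple reflection $s_i$. Define $\W^C\to\W^{C'}$ to be $\tau_i$ in these identifications. This map preserves $v$. By Lemma \ref{lem:tau} it preserves fundamental classes and integration. It also preserves the minuscule blocks of $\E$, since such a block has weight $0$ or $\pm1$ for every real coroot. Composing these maps gives $\W^+\cong\W^\theta$ for every alcove.

Suppose that the wall between $C$ and $C'$ belongs to a positive root that is not $\le v$. Then the two stability conditions agree in dimension $v$. After transport to $C_+$, the stable representations are also stable for $s_iC_+$. So no fixed point has a removable box of colour $i$, and the last reflection functor sends $\lambda$ to $\lambda\cup A_i$. By Lemma \ref{lem:tau}(b), our map is then the identity in dimension $v$.

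Now take an infinite gallery along a general segment from $C_+$ to the finite dominant cone in the hyperplane of level zero. For each $v$, all but finitely many steps are the identity. The composition is therefore a well-defined isomorphism $\W^+\cong\W$. This proves the first assertion of Theorem \ref{thm:D}.

\subsection{Nakajima's operators}

Transport $\mathsf e_i$ to $\cS(\nu,j)$, for all $j\in\Z^r$. Let $\psi^{(i)}$ denote the fermions in the $i$-th copy of $\F$, with $i$ read modulo $k$, and put $\phi^{(i)}=\sum_p\psi_p^{(i)}$. Up to signs, the raising Chevalley generators of $\widehat{\fsl}_k$ are
\[
E_i=\sum_p\psi^{(i)}_p\psi_p^{*(i+1)}\quad(0<i<k),\qquad E_0=\sum_p\psi^{(k)}_{p-r}\psi_p^{*(1)} .
\]
Put $\widehat E_i=-E_i(-1)^{h_i}$. With our tensor product convention,
\begin{equation}\label{eq:cov}
[\widehat E_i,\phi^{(i')}]=\delta_{i',i+1}\,\phi^{(i)}(-1)^{h_i}.
\end{equation}

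Let $\Psi^{(i')}$ be the operator $\Psi_{\vec s}$ for the $i'$-th basis vector $\vec s$ of $\Z^k$. It is induced by $\Phi\otimes\phi^{(i')}$, so the $\Psi^{(i')}$ satisfy the relations \eqref{eq:cov} with $\widehat E_i$.

They also satisfy these relations with $\mathsf e_i$. Indeed, \eqref{eq:main} at $\nu'=\nu$ and $j'=j$ gives $\E_0=\Gamma^{-1}$, so $\mathsf e_i$ commutes with $\Gamma$. The constant in \eqref{eq:main} for $\Psi^{(i')}$ does not depend on $i'$. So the claim follows from Lemma \ref{lem:tau}(a). Hence $Z=\mathsf e_i-\widehat E_i$ commutes with all $\Psi^{(i')}$.

Specialize to $\nu'=\nu$, where $\Phi=1$. Then $\bigoplus_j1\otimes Z$ acts on $M_\nu\otimes\F^{\otimes k}$ and commutes with the diagonal $\gh$ and with all $\phi^{(i')}$. It is homogeneous, so it commutes with each $\psi_p^{(i')}$. It kills the vectors $v_\nu\otimes\Lambda_N^{\otimes k}$, which correspond to $v=0$. These vectors generate the whole space under the $\psi_p^{(i')}$ and $\gh$. Therefore $Z=0$. The operator $\mathsf f_i$ is determined by $\mathsf e_i$ and $h_i$, and this completes the proof of Theorem \ref{thm:D}.\qed

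\appendix

\section{A degree bound}\label{app}

We use the basis of $\C^r$ that starts with $\mathbf u$. Say that a vector of $P_m\otimes\F$ has \emph{length} at most $d$ if it lies in $U(\gh)_{\le d}\,v_m\otimes\F$.

\begin{lemma}\label{lem:deg}
The vector $\zeta_s$ has length at most $\frac12s(s-1)$.
\end{lemma}

\begin{proof}
We may assume that $r\ge2$. For very general $m$, the module $P_m\otimes\F$ is a direct sum of parabolic Verma modules with highest weights $m\epsilon_1+n$, where $n_2\ge\dots\ge n_r$. The highest vector of such a summand has energy at least $\frac12\sum n_\alpha^2$.

Let $\Omega$ be the Sugawara operator $L_0$ of the diagonal $\gh$. On each summand it acts as the conformal weight of the highest vector plus the depth. It raises the length by at most one. Indeed, it is a linear combination of the Sugawara operators of the two factors, which preserve the length, and of a term linear in $J$.

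We start from $\zeta_0$, which has length $0$. Let $s\ge0$, and let $y=\psi\zeta_s$, where $\psi$ is the fermion mode that takes $|s\epsilon_1\rangle$ to $|(s+1)\epsilon_1\rangle$. The vector $y$ has no greater length than $\zeta_s$. By \eqref{eq:limit}, which holds for $P_m$ as well, its component along $\zeta_{s+1}$ is nonzero.

Pair $y$ with a descendant of a singular vector, and commute the generators of $\gh$ past $\psi$. This shows that $y$ has components only in the summands with $n=(s+1)\epsilon_1$ or $n=s\epsilon_1+\epsilon_2$. The energy of $y$ is $\frac12(s+1)^2$. So its component of the first kind is a multiple of $\zeta_{s+1}$. A component of the second kind has depth at most $s$. It has depth at least $1$, because the weight $(m+s+1)\epsilon_1$ does not occur in depth $0$.

Thus $y$ involves at most $s$ eigenvalues of $\Omega$ besides that of $\zeta_{s+1}$, and they differ from it because $m$ is general. A polynomial of degree at most $s$ in $\Omega$ therefore takes $y$ to $\zeta_{s+1}$. So the length grows by at most $s$.

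For $s\le0$, use instead the contraction that takes $|s\epsilon_1\rangle$ to $|(s-1)\epsilon_1\rangle$. The summands are now $n=(s-1)\epsilon_1$ and $n=s\epsilon_1-\epsilon_r$, and the depth in the second lies between $0$ and $-s$. So the length grows by at most $1-s$. In both cases this is the increment of $\frac12s(s-1)$.
\end{proof}

\end{document}
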